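\documentclass[journal,12pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}
\newtheorem{rem}{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title{The Classical Secret-Key Capacity is Lockable and Unboundedly Superadditive}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the secret-key capacity of a finite classical source, with unlimited two-way public discussion, is not additive. For every $\epsilon>0$ there are two independent sources, each of capacity at most $\epsilon$, whose joint capacity is at least $1/\epsilon$. We also prove that the capacity can be locked: erasing one bit of Alice's data, a bit which the eavesdropper already knows, can lower it from $r$ to at most $r/2+12$, for arbitrarily large $r$. Both results rest on a new converse for an explicit family of sources, valid for any number of rounds. Its proof moves an arbitrary protocol along the conditional majorization order to a normal form, in which each block of data is either public or almost uniform, and shows that this move gives little to the eavesdropper. Finally, we deduce that the Gohari--Anantharam upper bound can exceed the capacity by an arbitrarily large factor.
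\end{abstract}

\section{Introduction}

Shannon's theory of secrecy~\cite{Shannon} takes a shared key as given. In 1993, Maurer~\cite{Maurer} and Ahlswede and Csisz\'ar~\cite{AC} asked how much key can be created from noisy correlations. In their source model, Alice, Bob and an eavesdropper Eve observe independent repetitions of random variables $X$, $Y$ and $Z$ with joint distribution $P$. Alice and Bob may then talk over a public channel for as long as they wish. The largest rate at which they can agree on a key unknown to Eve is the \emph{secret-key capacity}, written $C(P)$ or $C(X;Y\|Z)$. No formula for it is known in general.

When Eve has no side information, the capacity is the mutual information $I(X;Y)$. It then has the following two properties:\footnote{Logarithms are to base $2$.}
\begin{enumerate}
\item $C(P\otimes P')=C(P)+C(P')$ for independent sources $P$ and $P'$;
\item $C(XJ;Y\|Z)\le C(X;Y\|Z)+\log d$ whenever $J$ takes at most $d$ values.
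\end{enumerate}
The first says that nothing is gained by processing unrelated sources together. The second says that a few bits of data are worth only a few bits of key. A quantity which violates the second property by an unbounded amount, for fixed $d$, is called \emph{lockable}. To our knowledge, it has remained open whether either property holds for general classical sources.

Additivity does hold if the discussion is one-way. With more than two honest parties it fails, as shown by Ac\'in, Cirac and Masanes~\cite{ACM}. For two honest parties, Prettico and Ac\'in~\cite{PA} gave evidence of non-additivity, conditional on the conjecture that certain sources have zero capacity. The related question of bipartite bound information was settled recently by Pauwels, Gisin and Renner~\cite{PGR}.

Locking was discovered by DiVincenzo \emph{et al.}~\cite{DHLST} for classical correlations in quantum states, and was then found for several entanglement measures~\cite{HHHO}. Renner and Wolf~\cite{RW} proved that giving one bit to Eve lowers the secret-key capacity by at most one bit. Christandl \emph{et al.}~\cite{CEHHOR} extended this to quantum states. They left open, also for classical sources, what happens when data is taken from Alice or Bob instead. The quantum version of that question is part of Problem~25 in the list~\cite{OQP}, and non-lockability has been shown for irreducible private states~\cite{HSKSY}.

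The obstacle is the lack of suitable converses. The intrinsic information~\cite{MW99} and its reduced version~\cite{RW} were improved upon by Gohari and Anantharam~\cite{GA}, whose bound is the strongest general one that we know of. That bound is subadditive (Lemma~\ref{lem:GA}), so it cannot detect a failure of property~1.

In this paper we show that both properties fail, by unbounded amounts. Theorem~\ref{theo:lock} determines the capacity of an explicit family of sources to leading order, and shows that it is lockable. We then apply this result to prove non-additivity (Theorem~\ref{theo:add}) and to show that the bound of~\cite{GA} is not tight (Theorem~\ref{the:GA}).

The strategy of the converse resembles that of the proof by Jabbour and Datta~\cite{JD} of their continuity bound for the Arimoto--R\'enyi conditional entropy, which builds on~\cite{AS} and on conditional majorization~\cite{Gour}. They concentrate probability separately for each value of the conditioning variable, enlarge the space so that a residual part is kept apart, and bound the two parts individually. We take similar steps, with the public transcript as the conditioning variable. The new point is that the concentration step can be made almost useless to Eve.

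Several ingredients are borrowed. Our rule for choosing what to concentrate is a variant of the density-restoring decompositions of communication complexity~\cite{GLMWZ,GPW}. We use the inner-product extractor~\cite{CG}, a two-sided conditioning familiar from information complexity~\cite{MI,BBCR}, and Beaver's multiplication triples~\cite{Beaver}. Forcing a guess between incompatible hypotheses is the idea behind~\cite{DHLST}.

\medskip
\noindent\textbf{Layout of the paper:} Section~\ref{sec:prelim} defines the capacity and our sources. The theorems are stated in Section~\ref{sec:main} and proved in Section~\ref{sec:proofs}. Section~\ref{sec:disc} lists some open problems, and three short lemmas are deferred to the Appendix.

\section{Mathematical preliminaries}\label{sec:prelim}

\subsection{Secret-key agreement}

All alphabets are finite. In a protocol on $n$ copies of a source, Alice and Bob use private randomness and exchange finitely many public messages, which form the transcript $T$. They then output keys $K_A,K_B\in\cK$. Given $(X^n,Y^n)$, the triple $(T,K_A,K_B)$ is independent of all other source variables. As each message depends only on the data of its sender and on earlier messages,
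\begin{equation}\label{eq:rect}
\Pr(t,k_A,k_B\mid x^n,y^n)=\alpha_{t,k_A}(x^n)\,\beta_{t,k_B}(y^n)
\end{equation}
for some non-negative functions $\alpha,\beta$. We regard the protocol as defined on all pairs $(x^n,y^n)$, including those of probability zero.

\begin{defi}
A rate $R$ is achievable if, for every $\epsilon>0$ and all large $n$, there is a protocol with $\log|\cK|\ge n(R-\epsilon)$ and
\begin{equation}\label{eq:ach}
\Pr(K_A\ne K_B)\le\epsilon,\qquad H(K_A|T,Z^n)\ge\log|\cK|-n\epsilon .
\end{equation}
The capacity $C$ is the supremum of the achievable rates.
\end{defi}

Requiring strong secrecy gives the same capacity~\cite{MW00}. We use three standard facts from~\cite{Maurer,AC}. First,
\begin{equation}\label{eq:upper}
C(X;Y\|Z)\le\min\{I(X;Y),I(X;Y|Z)\}.
\end{equation}
Second, every protocol satisfies $I(X^n;Y^n|T)\le nI(X;Y)$. Third, if $T$ is the transcript of a protocol on a single copy and $U$ is a function of $(X,T)$, then
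\begin{equation}\label{eq:lower}
C(X;Y\|Z)\ge H(U|T,Z)-H(U|T,Y).
\end{equation}

\subsection{The sources}

Fix integers $d\ge2$, $m\ge12$ and $r$ with $d+2\le2^r$. Let $\F$ be the field with $q=2^r$ elements, and put $N=q^m$. Write $\ip ab=\sum_u a_ub_u$ for $a,b\in\F^m$, and $[d]=\{1,\dots,d\}$.

\begin{defi}\label{def:source}
Let $J\in[d]$, $S\in\F$ and the \emph{blocks} $A_1,\dots,A_d,B_1,\dots,B_d\in\F^m$ be independent and uniform, and set $W=S+\ip{A_J}{B_J}$. In the source $P_{d,r,m}$, Alice and Bob receive
\[
X=(A_1,\dots,A_d,S),\qquad Y=(B_1,\dots,B_d,W).
\]
Eve's variable $Z$ consists of $J$, $A_J$, $B_J$ and a table with $q$ rows, indexed by $s\in\F$. Row $S$ contains $(A_i,B_i)_{i\ne J}$. Every other row is filled with fresh, independent, uniform vectors.
\end{defi}

We call the blocks with index $J$ \emph{correct} and the others \emph{incorrect}. The table is uniform whatever the value of $S$, so $Z$ is independent of $S$. On the other hand, $(Z,S)$ determines $(X,Y)$. Announcing $A_J$ therefore lets Bob compute $S$ and tells Eve nothing, whereas announcing an incorrect block lets Eve find $S$ in her table.

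Let $\E_0$ denote expectation over independent uniform $x$ and $y$. Given $J=j$, the pair $(X,Y)$ has density
\begin{equation}\label{eq:f}
f_j(x,y)=q\,\one\big[s+w=\ip{a_j}{b_j}\big]
\end{equation}
with respect to the uniform distribution. In particular, $I(X;Y)\le r$.

For $1\le\ell\le r$, we fix a surjective $\F_2$-linear map $\phi_\ell:\F\to\F_2^\ell$. Since $\ip{A_i}{B_i}$ is uniform given any non-zero value of $A_i$, for every $c\in\F_2^\ell$ we have
\begin{equation}\label{eq:hash}
\Pr\big(\phi_\ell(\ip{A_i}{B_i})=c\big)\le2^{-\ell}+1/N .
\end{equation}

\section{Main results}\label{sec:main}

Our first theorem compares the capacity with and without the index $J$ in Alice's hands.

\begin{theo}\label{theo:lock}
For the source $P_{d,r,m}$ we have $C(XJ;Y\|Z)=r$, while
\begin{equation}\label{eq:main}
\frac{r-\lceil\log r\rceil}{d}-3\;\le\;C(X;Y\|Z)\;\le\;\frac rd+2\log(d+2)+7+\frac{144\,dr}{m}.
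\end{equation}
\end{theo}

\begin{rem}
For $d=2$ and $m=288r$, erasing the single bit $J$ lowers the capacity from $r$ to at most $r/2+12$. For $d=r$ and $m=144r^2$, erasing $\lceil\log r\rceil$ bits lowers it from $r$ to $O(\log r)$. For $d=2$ and $m=1152$, one bit costs at least $r/4-11$, while $X$ and $Y$ each consist of $2305r$ bits. The loss can thus be proportional to the length of the honest parties' data.
\end{rem}

The second theorem shows that a source of small capacity can do the work of $J$.

\begin{theo}\label{theo:add}
Let $P=P_{d,r,m}$ with $m=144dr$, and suppose that $\ell:=\lceil\log(dr)\rceil\le r$. There is a source $P'=P_{X'Y'}$, in which Eve receives nothing, such that
\begin{gather}
C(P)\le\frac rd+2\log(d+2)+8,\qquad C(P')\le I(X';Y')\le d\ell,\label{eq:sep}\\
C(P\otimes P')\ge r-2d\ell-5.\label{eq:joint}
\end{gather}
Moreover, for every $\epsilon>0$ there are sources $P_1,P_2$ with
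\begin{equation}\label{eq:extreme}
C(P_1)\le\epsilon,\qquad C(P_2)\le\epsilon,\qquad C(P_1\otimes P_2)\ge1/\epsilon .
\end{equation}
\end{theo}

\begin{rem}
For $d=2$ and $r=256$, the separate capacities are at most $140$ and $18$, and the joint capacity is at least $215$. The contribution of $P'$ cannot be imitated by a shared key of rate $C(P')$, since such a key raises the capacity only by its own rate~\cite{RW,CEHHOR}.
\end{rem}

Gohari and Anantharam~\cite{GA} proved that $C(P)\le B(P)$, where
\begin{equation}\label{eq:GA}
B(P):=\inf_{E}\Big\{I(X;Y|E)+\max_{U,V}\big[I(V;E|U)-I(V;Z|U)\big]\Big\}.
\end{equation}
The infimum is over channels from $(X,Y,Z)$ to $E$, and the maximum is over Markov chains $(U,V)-(X,Y)-(Z,E)$.

\begin{theo}\label{the:GA}
The source $P$ of Theorem~\ref{theo:add} satisfies $B(P)\ge r-3d\ell-5$. In particular, for $r=d^2$ both $B(P)-C(P)$ and $B(P)/C(P)$ tend to infinity with $d$.
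\end{theo}

\section{Proof of the main results}\label{sec:proofs}

\subsection{Proof ingredients: patterns and concentration}

In $n$ copies of the source, Alice holds an array $A=(A_{k,i})_{k\in[n],i\in[d]}$ of blocks. We write $A_k$ for the blocks of copy $k$.

\begin{defi}
A \emph{pattern} is a sequence $e=(e_1,\dots,e_n)$ in which each $e_k\subseteq[d]$ is empty, a singleton, or all of $[d]$. Put
\[
|e|=\sum_k|e_k|,\qquad \omega(e)=\sum_k\min\{|e_k|,2\},\qquad a_e=(a_{k,i})_{k\in[n],\,i\in e_k}.
\]
\end{defi}

There are $(d+2)^n$ patterns. Given a random variable $T$, abbreviate $p(a_e|t)=\Pr(A_e=a_e|T=t)$, with $e$ regarded as fixed. For each $(t,a)$, let $e(t,a)$ be a pattern that maximizes
\begin{equation}\label{eq:score}
q^{-\omega(e)}\,N^{|e|}\,p(a_e|t).
\end{equation}
Ties are broken by a fixed rule, and the choice is arbitrary if $\Pr(T=t)=0$. The \emph{concentrating message} is $M=(e,A_e)$ with $e=e(T,A)$.

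Passing from $T$ to $(T,M)$ splits each column of the matrix $P_{AT}$ into columns in which the selected blocks are deterministic. The new matrix conditionally majorizes the old one. The next lemma says that the other blocks are left nearly uniform.

\begin{lem}\label{lem:conc}
With $e=e(T,A)$,
\[
H(A|T,M)\ge\E\big[nd-|e|\big]\log N-n\big(2r+\log(d+2)\big).
\]
\end{lem}

\begin{proof}
Comparing $e$ in \eqref{eq:score} with the pattern that selects every block gives
\[
\log\frac{p(a_e|t)}{p(a|t)}\ge(nd-|e|)\log N-2nr .
\]
Since $M$ is a function of $(T,A)$,
\[
H(A|T,M)=\E\log\frac{p(A_e|T)}{p(A|T)}-\E\log\frac{p(A_e|T)}{\Pr(M|T)} .
\]
The last ratio has expectation at most $(d+2)^n$, because $\sum_{a_e}p(a_e|t)=1$ for each fixed pattern. Jensen's inequality completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:lock}}

We begin with the easy statements. If Alice knows $J$, she announces $J$ and $A_J$, and Bob computes $S=W+\ip{A_J}{B_J}$. This is a perfect key of $r$ bits. It is optimal by \eqref{eq:upper}, since $I(XJ;Y|Z)\le H(Y|Z)\le H(S)=r$.

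For the lower bound in \eqref{eq:main}, let $\ell=\lceil\log r\rceil$. Alice announces $A_1$ and $\phi_\ell(S)$. Bob computes $\hat S=W+\ip{A_1}{B_1}$ and publicly accepts if $\phi_\ell(\hat S)=\phi_\ell(S)$. Let $U=S$ if he accepts, and $U=0$ otherwise. The event $J=1$ alone gives $H(U|T,Z)\ge(r-\ell)/d$. By \eqref{eq:hash} and Fano's inequality,
\[
H(U|T,Y)\le1+r(2^{-\ell}+1/N)\le3 .
\]
The lower bound now follows from \eqref{eq:lower}.

We turn to the upper bound. Consider any protocol satisfying \eqref{eq:ach} with $\epsilon\le1/10$. The pair $(Z^n,S^n)$ determines $(X^n,Y^n)$, and by \eqref{eq:rect} the two keys are independent given $(T,Z^n,S^n)$. Hence
\[
H(K_A|T,Z^n)\le nr+H(K_A|K_B)\le nr+1+\epsilon\log|\cK| .
\]
As $r\ge2$, this and \eqref{eq:ach} give the crude estimate
\begin{equation}\label{eq:crude}
\log|\cK|\le2nr .
\end{equation}

\medskip
\noindent\textbf{Step A: Concentrating.}
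Let $M_A=(e,A_e)$ be the concentrating message for Alice's array given $T$. Let $M_B=(e',B_{e'})$ be the one for Bob's array given $T$. They are functions of $(T,X^n)$ and $(T,Y^n)$, respectively. Appending them to $T$ thus yields another protocol, and \eqref{eq:rect} holds with $T^+=(T,M_A,M_B)$ in place of $T$. We call the blocks selected by $e$ and $e'$ \emph{published}.

Define the following sets of copies:
\begin{align*}
\cL&=\{k:e_k\not\subseteq\{J_k\}\}, & \cO&=\{k:J_k\in e_k\cup e_k'\},\\
\cL'&=\{k:e'_k\not\subseteq\{J_k\}\}, & \cG&=\{k:e_k\cup e'_k=\{J_k\}\}.
\end{align*}
An incorrect block is published in the copies of $\cL\cup\cL'$, and a correct block in those of $\cO$. Note that $\cG=\cO\setminus(\cL\cup\cL')$.

\medskip
\noindent\textbf{Step B: Enlarging.}
We enlarge the conditioning variable further, to
\[
\Gamma=\big(T^+,\,J^n,\,(S_k,W_k)_{k\in\cO}\big).
\]
Then
\begin{equation}\label{eq:split}
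H(K_A|T,Z^n)\le H(\Gamma|T,Z^n)+I(K_A;K_B|\Gamma)+H(K_A|K_B).
\end{equation}
The first term is the price of the enlargement, and the second is the key that survives it.

\medskip
\noindent\textbf{Step C: Flatness of the unpublished blocks.}
Put $\Xi=(T^+,K_A,J^n,S^n,Y^n)$. Since $M_B$ is a function of $(T,Y^n)$, and $(T,M_A)$ is the transcript of a protocol,
\begin{align*}
I(A;\Xi|T,M_A)&\le I(X^n;Y^n|T,M_A)+H(K_A,J^n,S^n)\\
&\le nr+\log|\cK|+n\log d+nr .
\end{align*}
Define
\[
\delta_k=\E\big[d-|e_k|\big]\log N-H(A_k|\Xi,A_{<k}).
\]
By the chain rule, Lemma~\ref{lem:conc}, \eqref{eq:crude} and $d+2\le2^r$, we have $\sum_k\delta_k\le8nr$.

Fix $(k,i)$ and let $G^*=(\Xi,A_{<k},(A_{k,i'})_{i'\ne i})$. Published blocks are functions of $\Xi$, and each unpublished block has entropy at most $\log N$. Therefore
\begin{equation}\label{eq:def}
\Pr(i\notin e_k)\log N-H(A_{k,i}|G^*)\le\delta_k .
\end{equation}
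Let $G$ be any function of $G^*$, and let $\cE$ be an event that is determined by $G$ and implies $i\notin e_k$. The quantity $\log N-H(A_{k,i}|G^*=g)$ is non-negative, and conditioning reduces entropy. So \eqref{eq:def} gives
\[
\sum_{g\in\cE}\Pr(G=g)\big[\log N-H(A_{k,i}|G=g)\big]\le\delta_k .
\]
Lemma~\ref{lem:tail}, with $\lambda=\frac14\log N=mr/4$, then yields
\begin{equation}\label{eq:flat}
\Pr\Big(\cE\ \text{and}\ N\Pr(A_{k,i}|G)>N^{1/4}\Big)\le\frac{4(\delta_k+1)}{mr}.
\end{equation}

The same argument applies to Bob, with $\Xi'=(T^+,K_A,J^n,W^n,X^n)$ in place of $\Xi$ and $B_{>k}$ in place of $A_{<k}$. It gives the analogue of \eqref{eq:flat} with numbers $\delta'_k$ satisfying $\sum_k\delta'_k\le8nr$. We set
\begin{equation}\label{eq:eta}
\eta_k=\frac{4(\delta_k+\delta_k'+2)}{mr},\qquad\text{so that}\qquad\sum_k\eta_k\le\frac{72n}{m}.
\end{equation}

\medskip
\noindent\textbf{Step D: Bounding the terms individually.}

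\smallskip
\textbf{Step D.1: The price of the enlargement.}
We first show that Eve can almost determine $S_\cL=(S_k)_{k\in\cL}$ from the pattern $e$ alone:
\begin{equation}\label{eq:decode}
H(S_\cL|T,Z^n,e)\le n .
\end{equation}
For $D\subseteq\cL$, let $e^D$ be the pattern obtained from $e$ on replacing $e_k$ by $e_k\cap\{J_k\}$ for each $k\in D$. Then $\omega(e^D)\le\omega(e)-|D|$. Since $e$ maximizes \eqref{eq:score}, the true array satisfies
\begin{equation}\label{eq:heavy}
N^{|e|}\,p(a_e|t)\ge q^{|D|}\,N^{|e^D|}\,p(a_{e^D}|t)\qquad\text{for all }D\subseteq\cL .
\end{equation}

For $s\in\F^{\cL}$, Eve can form a candidate $a_e^{(s)}$. She takes the correct blocks, which she knows, and reads the incorrect blocks of copy $k$ from row $s_k$ of her table. Call $s$ \emph{admissible} if this candidate satisfies \eqref{eq:heavy}. The set of admissible $s$ is a function of $(T,Z^n,e)$, and it contains $S_\cL$.

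Condition on $(T,J^n,X^n,Y^n)$, and let $s$ differ from $S_\cL$ exactly on the set $D$. On $e^D$ the candidate agrees with the true array. Its other entries come from fresh rows, so they are independent and uniform. Consequently the ratio
\[
N^{|e|-|e^D|}\,\frac{p(a^{(s)}_e|t)}{p(a_{e^D}|t)}
\]
has mean $1$. By Markov's inequality, $s$ is admissible with probability at most $q^{-|D|}$. There are at most $q^{|D|}$ such $s$ for each $D$, so the expected number of admissible $s$ is at most $2^n$. Jensen's inequality gives \eqref{eq:decode}. In the same way, $H(S_{\cL'}|T,Z^n,e')\le n$.

Now $\Gamma$ is a function of $T$, $Z^n$, $e$, $e'$, $S_\cL$, $S_{\cL'}$ and $S_\cG$. Hence
\begin{equation}\label{eq:price}
H(\Gamma|T,Z^n)\le2n\log(d+2)+2n+r\,\E|\cG| .
\end{equation}

\smallskip
\textbf{Step D.2: Upper bounding $\E|\cG|$.}
Fix $k$ and let $\Pi=(T^+,X_{<k},Y_{>k})$. Given $(X_{<k},Y_{>k})$, the variables $X_{>k}$ and $Y_{<k}$ are independent of each other and of copy $k$. Averaging \eqref{eq:rect} over them shows that
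\[
\Pr(\Pi=\pi\mid J_k=j,X_k=x,Y_k=y)=\alpha_\pi(x)\beta_\pi(y).
\]
Here the non-negative functions $\alpha_\pi,\beta_\pi$ do not depend on $j$, and $\sum_\pi\alpha_\pi(x)\beta_\pi(y)=1$ for all $(x,y)$. Let $\mathcal P_j$ be the set of $\pi$ for which $e_k\cup e'_k=\{j\}$. These sets are disjoint.

Write $\bar\alpha_{\pi,i}(x)$ for the average of $\alpha_\pi(x)$ over the block $a_i$. Call $x$ \emph{flat at $i$} if $\alpha_\pi(x)\le N^{1/4}\bar\alpha_{\pi,i}(x)$, and similarly for $y$. On the event $J_k\ne i$, the block $A_{k,i}$ is a priori uniform given the other variables of $(J_k,X_k,Y_k)$. On this event, therefore,
\[
\frac{\alpha_\Pi(X_k)}{\bar\alpha_{\Pi,i}(X_k)}=N\Pr(A_{k,i}|G),\qquad G=\big(\Pi,J_k,Y_k,S_k,(A_{k,i'})_{i'\ne i}\big).
\]
This $G$ is a function of $G^*$. We apply \eqref{eq:flat} with $\cE=\{J_k\ne i,\ i\notin e_k\}$, and its analogue for Bob, for every $i$. The probability that $k\in\cG$ while $X_k$ or $Y_k$ fails to be flat at some $i\ne J_k$ is thus at most $d\eta_k$.

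For $\pi\in\mathcal P_j$, let $u_\pi(x)$ equal $\alpha_\pi(x)$ if $x$ is flat at all $i\ne j$, and $0$ otherwise. Define $v_\pi(y)$ from $\beta_\pi$ in the same way. We have shown that
\begin{equation}\label{eq:G1}
\Pr(k\in\cG)\le d\eta_k+\frac1d\sum_{j}\sum_{\pi\in\mathcal P_j}\E_0[u_\pi v_\pi f_j].
\end{equation}

We next replace $f_j$ by the product $f_1\cdots f_d$, which no longer depends on $j$. For $I\subseteq[d]$ put $F_I=\prod_{i\in I}f_i$. Since $\Pr(\ip{A_i}{B_i}=c)\le1/q+1/N$ for every $c$, and since $d\le q$ and $m\ge12$,
\begin{equation}\label{eq:mass}
\E_0F_I\le(1+q/N)^d\le1+1/q .
\end{equation}
Let $\pi\in\mathcal P_j$, $j\in I$ and $i\notin I$. In terms of the additive characters $\chi$ of $\F$,
\[
f_i-1=\sum_{\chi\ne1}\chi(s+w)\,\chi(\ip{a_i}{b_i}).
\]
Fix all variables except $a_i$ and $b_i$; this fixes $F_I$. By flatness, the mean of $u_\pi^2$ over $a_i$ is at most $N^{1/4}\bar\alpha_{\pi,i}^2$, and likewise for $v_\pi$. Applying Lemma~\ref{lem:lindsey} and then averaging over the other variables gives
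\[
\big|\E_0[u_\pi v_\pi F_I(f_i-1)]\big|\le qN^{-1/4}\,\E_0[\bar\alpha_{\pi,i}\bar\beta_{\pi,i}F_I]=qN^{-1/4}\,\E_0[\alpha_\pi\beta_\pi F_I].
\]
By \eqref{eq:mass}, the sum of the right-hand side over $\pi$ is at most $2qN^{-1/4}\le2/q^2$. Adding the indices $i\ne j$ one at a time, we obtain
\[
\sum_{\pi\in\mathcal P_j}\E_0[u_\pi v_\pi f_j]\le\sum_{\pi\in\mathcal P_j}\E_0[\alpha_\pi\beta_\pi F_{[d]}]+\frac2q .
\]
As the sets $\mathcal P_j$ are disjoint, the first terms on the right add up over $j$ to at most $\E_0F_{[d]}$. With \eqref{eq:G1} and \eqref{eq:mass}, this gives $\Pr(k\in\cG)\le d\eta_k+1/d+3/q$. Since $3r/q\le2$,
\begin{equation}\label{eq:good}
r\,\E|\cG|\le\frac{nr}{d}+2n+rd\sum_k\eta_k .
\end{equation}

\smallskip
\textbf{Step D.3: The surviving key.}
By the chain rule,
\begin{equation}\label{eq:diff}
I(K_A;K_B|\Gamma)\le I(X^nK_A;Y^nK_B|\Gamma)-I(X^n;Y^n|\Gamma,K_A).
\end{equation}
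We show that both terms on the right are close to $r\,\E[n-|\cO|]$.

Let $\mu$ be the joint law of $(J^n,X^n,Y^n,T^+,K_A,K_B)$. For a fixed set $O\subseteq[n]$, let $\mu_O$ be the law obtained from the same protocol when, in each copy outside $O$, the variables $J_k,X_k,Y_k$ are independent and uniform. By \eqref{eq:f}, $\mu=q^{\,n-|O|}\mu_O$ on the support of $\mu$.

Let $\gamma$ be a value of $\Gamma$, and let $O(\gamma)$ be the corresponding value of $\cO$. For $k\in O(\gamma)$, the value $\gamma$ fixes $J_k$, $S_k$, $W_k$ and at least one of the two correct blocks. The factor $f_{J_k}(x_k,y_k)$ is then a function of one party's data only. By \eqref{eq:rect}, the pairs $(X^n,K_A)$ and $(Y^n,K_B)$ are therefore independent under $\mu_{O(\gamma)}(\cdot|\gamma)$. Mutual information is at most the relative entropy to any product distribution, so
\begin{align}
I(X^nK_A;Y^nK_B|\Gamma)&\le r\,\E[n-|\cO|]+\E\log\frac{\mu_{O(\Gamma)}(\Gamma)}{\mu(\Gamma)}\notag\\
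&\le r\,\E[n-|\cO|]+n .\label{eq:up}
\end{align}
The last line uses Jensen's inequality and $\sum_\gamma\mu_{O(\gamma)}(\gamma)\le2^n$.

For the other term, put $\Omega_k=(\Gamma,K_A,X_{<k},Y_{>k})$. The chain rule gives
\begin{equation}\label{eq:chain}
I(X^n;Y^n|\Gamma,K_A)\ge\sum_kI(X_k;Y_k|\Omega_k).
\end{equation}
Fix a value $g$ of $\Omega_k$ for which $k\notin\cO$, and let $j$ be the value of $J_k$ that it specifies. Call $a\in\F^m$ \emph{light} if $N\Pr(A_{k,j}=a|g)\le N^{1/4}$, and similarly for $b$. Consider the event that $A_{k,j}$ and $B_{k,j}$ are both light and $S_k+W_k=\ip{A_{k,j}}{B_{k,j}}$. The equation always holds, so the conditional probability $p_g$ of this event is the probability that both blocks are light.

Now evaluate the same event under the product of the conditional marginals of $X_k$ and $Y_k$. Expand the indicator of the equation in characters. The trivial character contributes at most $1/q$. For a non-trivial $\chi$, the function
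\[
u(a)=N\,\one[a\text{ light}]\ \E\big[\chi(S_k)\one[A_{k,j}=a]\,\big|\,g\big]
\]
has mean square at most $N^{1/4}$, as does its analogue for Bob. By Lemma~\ref{lem:lindsey}, the event has probability at most $1/q+N^{-1/4}\le2/q$. Data processing for the relative entropy then gives
\[
I(X_k;Y_k|\Omega_k=g)\ge p_g(r-1)-1 .
\]

The variable $\Omega_k$ is a function of $(\Xi,A_{<k})$, and also of $(\Xi',B_{>k})$. We may thus apply \eqref{eq:flat} and its analogue with $G=\Omega_k$ and $\cE=\{J_k=i,\ k\notin\cO\}$, for each $i$. The probability that $k\notin\cO$ and a correct block is not light is at most $d\eta_k$. Inserting this in \eqref{eq:chain},
\begin{equation}\label{eq:low}
I(X^n;Y^n|\Gamma,K_A)\ge r\,\E[n-|\cO|]-2n-rd\sum_k\eta_k .
\end{equation}
Together, \eqref{eq:diff}, \eqref{eq:up} and \eqref{eq:low} yield
\begin{equation}\label{eq:surv}
I(K_A;K_B|\Gamma)\le3n+rd\sum_k\eta_k .
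\end{equation}

\medskip
\noindent\textbf{Step E: Combining the bounds.}
Insert \eqref{eq:price}, \eqref{eq:good} and \eqref{eq:surv} into \eqref{eq:split}. With \eqref{eq:eta}, \eqref{eq:ach} and Fano's inequality, we get
\[
(1-\epsilon)\frac{\log|\cK|}{n}\le\frac rd+2\log(d+2)+7+\frac{144\,dr}{m}+\epsilon+\frac1n .
\]
Letting $n\to\infty$ and then $\epsilon\to0$ proves the upper bound in \eqref{eq:main}. \hfill$\square$

\subsection{Proof of Theorem~\ref{theo:add}}

Write $\phi=\phi_\ell$. For $i\in[d]$, let $A_i',B_i'\in\F^m$ and $U_i\in\F_2^\ell$ be independent and uniform, and set $V_i=U_i+\phi(\ip{A_i'}{B_i'})$. The source $P'$ gives $X'=(A_i',U_i)_i$ to Alice and $Y'=(B_i',V_i)_i$ to Bob. Its density with respect to the uniform distribution is at most $2^{d\ell}$, so $I(X';Y')\le d\ell$. With \eqref{eq:upper} and Theorem~\ref{theo:lock}, this proves \eqref{eq:sep}.

Given one copy of each source, Alice and Bob identify $J$ without exposing any block. For every $i$ they announce $\tilde A_i=A_i+A_i'$ and $\tilde B_i=B_i+B_i'$, respectively. They then announce
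\[
\phi\big(S+\ip{A_i'}{\tilde B_i}\big)+U_i\qquad\text{and}\qquad\phi\big(W+\ip{\tilde A_i}{B_i'}\big)+V_i .
\]
In characteristic two, the sum of these two strings and $\phi(\ip{\tilde A_i}{\tilde B_i})$ equals
\[
\phi\big(S+W+\ip{A_i}{B_i}\big),
\]
which vanishes for $i=J$. Let $\hat J$ be the first index for which it vanishes. By \eqref{eq:hash},
\[
\Pr(\hat J\ne J)\le d(2^{-\ell}+1/N)\le2/r .
\]
Finally, Alice announces $A_{\hat J}$.

If $\hat J=J$, Bob can compute $S$. Fano's inequality therefore gives $H(S|T,Y,Y')\le3$.

The masked vectors are uniform and independent of $(S,Z)$, so after they are announced Eve's uncertainty about $S$ is still $r$. The next messages comprise $2d\ell$ bits. They determine $\hat J$, and Eve knows $J$. The last message is already known to her if $\hat J=J$, so it reduces her uncertainty by at most $r\Pr(\hat J\ne J)\le2$. Hence $H(S|T,Z)\ge r-2d\ell-2$, and \eqref{eq:joint} follows from \eqref{eq:lower}.

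To prove \eqref{eq:extreme} we dilute the sources. For $0<p<1$, let $P_{(p)}$ deliver a sample of $P$ with probability $p$, and otherwise a blank symbol to all three parties. Define $P'_{(p)}$ likewise. For any $\zeta>0$, Alice and Bob can use $\lceil(p+\zeta)n\rceil$ copies of $P$ and public randomness to simulate $n$ copies of $P_{(p)}$, with failure probability tending to zero. Thus $C(P_{(p)})\le pC(P)$, and similarly $C(P'_{(p)})\le pC(P')$.

Conversely, $n$ copies of $P_{(p)}\otimes P'_{(p)}$ contain at least $(p-\zeta)n$ samples of each source with probability tending to one, at positions known to everyone. Pairing these samples gives
\[
C(P_{(p)}\otimes P'_{(p)})\ge p\,C(P\otimes P').
\]
Take $r=d^2$ and $p=d^{-3/2}$. By \eqref{eq:sep}, both separate capacities are $O(d^{-1/2}\log d)$. By \eqref{eq:joint}, the joint capacity is at least $d^{1/2}-O(d^{-1/2}\log d)$. Choosing $d$ large proves \eqref{eq:extreme}. \hfill$\square$

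\subsection{Proof of Theorem~\ref{the:GA}}

Taking $E$ constant in \eqref{eq:GA} gives $B(P')\le I(X';Y')\le d\ell$. By Lemma~\ref{lem:GA} and \eqref{eq:joint},
\[
B(P)\ge B(P\otimes P')-B(P')\ge C(P\otimes P')-d\ell\ge r-3d\ell-5 .
\]
For $r=d^2$ this is $d^2-O(d\log d)$, while $C(P)\le d+O(\log d)$ by \eqref{eq:sep}. \hfill$\square$

\section{Discussion and open problems}\label{sec:disc}

We have shown that the secret-key capacity of classical sources is neither additive nor stable under the loss of a single bit. Consequently, no subadditive quantity that bounds the capacity from above can match it, even up to a constant factor, on all sources. In the quantum locking of~\cite{DHLST}, testing a wrong hypothesis destroys the data. Here the data survive the test, but their secrecy does not. The second source in Theorem~\ref{theo:add} helps because it allows the tests to be made in private, although it contains little key itself.

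Several questions remain. The capacities of $P_1$ and $P_2$ in \eqref{eq:extreme} are arbitrarily small, but we do not show that they can be exactly zero. Whether two classical sources of zero capacity can jointly yield a key is not settled here. In our examples one bit locks about half of the capacity, and we do not know whether it can lock almost all of it. Finally, Eve's table makes her alphabet very large. It would be interesting to find the smallest alphabets on which additivity fails.

\appendices

\section{Further tools for the proofs}

The first lemma is the standard estimate behind the inner-product extractor~\cite{CG}.

\begin{lem}\label{lem:lindsey}
Let $\chi$ be a non-trivial additive character of $\F$, and let $u,v:\F^m\to\mathbb R$. For independent uniform $a,b\in\F^m$,
\[
\big|\E[u(a)v(b)\chi(\ip ab)]\big|\le N^{-1/2}\big(\E[u(a)^2]\,\E[v(b)^2]\big)^{1/2}.
\]
\end{lem}

\begin{proof}
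The rows of the $N\times N$ matrix $\chi(\ip ab)$ are distinct characters of $\F^m$. They are therefore orthogonal, and the matrix has operator norm $\sqrt N$.
\end{proof}

\begin{lem}\label{lem:tail}
Let $U$ take values in a set of size $N$, let $\cE$ be an event determined by a random variable $G$, and put
\[
\delta=\sum_{g\in\cE}\Pr(G=g)\big[\log N-H(U|G=g)\big].
\]
Then, for every $\lambda>0$,
\[
\Pr\big(\cE\text{ and }N\Pr(U|G)>2^\lambda\big)\le\frac{\delta+1}{\lambda}.
\]
\end{lem}

\begin{proof}
Let $\Lambda=\log(N\Pr(U|G))$. Then $\E[\one_\cE\Lambda]=\delta$ and $\E[2^{-\Lambda}]\le1$. Since $\max\{-\Lambda,0\}\le2^{-\Lambda}$, it follows that $\E[\one_\cE\max\{\Lambda,0\}]\le\delta+1$. Now apply Markov's inequality.
\end{proof}

\begin{lem}\label{lem:GA}
For any two sources, $B(P_1\otimes P_2)\le B(P_1)+B(P_2)$.
\end{lem}

\begin{proof}
Choose $E=(E_1,E_2)$, with $E_i$ generated from source $i$ by an independent channel. The first term in \eqref{eq:GA} is then additive. For the second we use the usual telescoping identity:
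\begin{align*}
I(V;E_1E_2|U)-I(V;Z_1Z_2|U)={}&\big[I(V;E_1|U,Z_2)-I(V;Z_1|U,Z_2)\big]\\
&+\big[I(V;E_2|U,E_1)-I(V;Z_2|U,E_1)\big].
\end{align*}
By independence, $(U,V,Z_2)-(X_1,Y_1)-(Z_1,E_1)$ and $(U,V,E_1)-(X_2,Y_2)-(Z_2,E_2)$ are Markov chains. Each bracket is thus at most the corresponding single-source maximum. Taking the infimum over $E_1$ and $E_2$ proves the claim.
\end{proof}

\end{document}
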